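\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\renewcommand\a{\alpha}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\A}{{\mathbb{A}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}

\begin{document}

\title{Sharp thresholds for Whittaker expansions and cuspidality on $E_6$, $E_7$, and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study automorphic representations of split groups of type $E_6$, $E_7$, and $E_8$ which have a small local component. We show that the vectors in such a representation are determined by their degenerate Whittaker integrals whenever the wavefront set of one component omits the orbit $A_2$. This is optimal: we construct a residual representation attached to $A_2$ on which all of these integrals vanish. We then address Piatetski-Shapiro's question of how small the Gelfand-Kirillov dimension of a component of a cuspidal representation can be. Over a number field with a real place the answers for the three groups are exactly 29, 42, and 78. Over a totally imaginary field the answer is 29 for $E_6$ and 92 for $E_8$, while for $E_7$ we show that it lies between 50 and 52.
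\end{abstract}

\section{Introduction}

A classical modular form can be recovered from its $q$-expansion. On a split group $G$ over a number field $k$, with adele ring $\A$ and maximal unipotent subgroup $N$, the closest analogs of the terms of that expansion are the integrals
\begin{equation}\label{whit}
 W_\psi(F)(g) \ = \ \int_{N(k)\backslash N(\A)} F(ng)\,\psi(n)^{-1}\,dn\,,
\end{equation}
where $\psi$ is a character of $N(k)\backslash N(\A)$. The \emph{support} of $\psi$ is the set of simple roots on whose root groups it is nontrivial. Piatetski-Shapiro and Shalika recovered cusp forms on $GL(n)$ from these integrals. On other groups they can lose information, but one expects less to be lost when the representation is small.

Miller and Sahi \cite{MS} proved a theorem of this kind for $E_6$ and $E_7$. If one component of an automorphic representation is minimal, then its vectors are determined by the integrals (\ref{whit}) for characters supported on at most one root. They deduced that every component of a cuspidal representation has Gelfand-Kirillov dimension at least 16 or 26, respectively. Gourevitch, Gustafsson, Kleinschmidt, Persson, and Sahi \cite{red,ntm} extended both statements to next-to-minimal representations and to $E_8$, which raises the bounds for the three groups to 20, 27, and 56. In this paper we find the limits of the two statements.

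Throughout, $G$ is a split simple group of type $E_6$, $E_7$, or $E_8$ over $k$, of any isogeny type. An automorphic representation means an irreducible subspace $\pi=\otimes\pi_v$ of the automorphic forms. We write $WF(\pi_v)$ for the complexified wavefront set (see section~\ref{sec:exp}); half its dimension is the Gelfand-Kirillov dimension of $\pi_v$. Nilpotent orbits are named by their Bala-Carter labels, and simple roots are numbered as in Bourbaki.

\begin{thm}\label{thm:whit}
Let $k$ be any number field.
\begin{enumerate}
\item[(a)] Let $\pi$ be an automorphic representation of $G$ such that $WF(\pi_v)$ does not contain the orbit $A_2$ for at least one place $v$. Then every $F\in\pi$ is determined by the integrals (\ref{whit}) in which the support of $\psi$ consists of pairwise orthogonal roots.
\item[(b)] There is a square-integrable automorphic representation $\pi$ of $G$ such that $WF(\pi_v)$ is the closure of the orbit $A_2$ for almost all $v$, and $W_\psi(F)\equiv 0$ for every $F\in \pi$ and every $\psi$.
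\end{enumerate}
\end{thm}

\begin{cor}
The vectors of an automorphic representation of $E_6$, $E_7$, or $E_8$ are determined by the integrals (\ref{whit}) if some component has Gelfand-Kirillov dimension less than 21, 33, or 57, respectively. None of these numbers can be increased.
\end{cor}

These numbers are half the dimension of the orbit $A_2$. Part (b) shows that Whittaker expansions are no longer available from this orbit onward. Nevertheless, cusp forms first appear considerably later. Define an orbit $\cO(G,k)$, of dimension $2d(G,k)$, as follows.
\begin{center}\begin{tabular}{|c|c|c|c|c|}
\hline
$G$ & $k$ & $\cO(G,k)$ & Weighted diagram & $d(G,k)$\\ \hline
$E_6$ & arbitrary & $D_4(a_1)$ & 000200 & 29\\
$E_7$ & has a real place & $A_2+3A_1$ & 0200000 & 42\\
$E_8$ & has a real place & $2A_2$ & 20000000 & 78\\
$E_8$ & totally imaginary & $D_4(a_1)+A_2$ & 02000000 & 92\\ \hline
$E_7$ & totally imaginary & $A_3+A_2+A_1$ & 0000200 & 50\\ \hline
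\end{tabular}\end{center}
In the language of \cite{MS}, each of these orbits contains the open character variety orbit of a maximal parabolic subgroup, and $d(G,k)$ is the dimension of its unipotent radical.

\begin{thm}\label{thm:cusp}
Let $k$ be any number field.
\begin{enumerate}
\item[(a)] If $\pi$ is a cuspidal automorphic representation of $G$, then $WF(\pi_v)$ contains $\cO(G,k)$ for every place $v$.
\item[(b)] In the first four rows of the table there is a cuspidal $\pi$ with a component whose wavefront set is the closure of $\cO(G,k)$. In the last row there is one with a component whose wavefront set is the closure of the 104-dimensional orbit $A_4+A_1$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:PS}
In the first four rows, the smallest Gelfand-Kirillov dimension of a component of a cuspidal automorphic representation is exactly $d(G,k)$. In the last row it is at least 50 and at most 52. The same holds if the size of $\pi$ is measured globally, as half the largest dimension of an orbit which supports a nonzero Fourier coefficient.
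\end{cor}

This answers the question of Piatetski-Shapiro recorded in \cite{MS}, except for $E_7$ over a totally imaginary field, where we have not determined the exact value. None of the orbits in part (b) is distinguished over $\C$, so the folklore conjecture stated in \cite{MS} fails for all three groups over every number field.

The correct form of that conjecture involves rational Levi subgroups. Call a nilpotent element of $\fg(k)$ \emph{$k$-distinguished} if it lies in no Levi subalgebra of a proper $k$-parabolic subalgebra. Ginzburg \cite{Gi} conjectured, and Gomez, Gourevitch, and Sahi \cite{GGS} proved, that the maximal orbits supporting Fourier coefficients of a cusp form have this property. Our lower bound comes from locating such elements.

\begin{thm}\label{thm:orbits}
The closure of the complex orbit of any $k$-distinguished nilpotent element of $\fg(k)$ contains $\cO(G,k)$.
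\end{thm}

We should mention some other closely related work. For classical groups, lower bounds go back to Li \cite{Li}, and Jiang and Liu \cite{JL} showed for symplectic groups that there are further constraints over totally imaginary fields. Bossard, Kleinschmidt, and Pioline \cite{BKP} argued from the noncompactness of real stabilizers that there should be no cusp forms attached to $A_2$, and named $A_2+3A_1$ as an orbit where they might occur on $E_7$. Theorem~\ref{thm:whit}(a) is a short deduction from the reduction principle of \cite{red}, and the main content of that theorem is its sharpness. The local representations used for theorem~\ref{thm:cusp}(b) are known ones: Borel-de Siebenthal discrete series (see \cite{GW}), and supercuspidal representations of depth zero \cite{AGS,CMO}.

Section~\ref{sec:exp} recalls the general results on Fourier coefficients that we need, and section~\ref{sec:small} proves part (a) of theorems~\ref{thm:whit} and~\ref{thm:cusp}. The two constructions occupy sections~\ref{sec:res} and~\ref{sec:cusp}. Theorem~\ref{thm:orbits} is proven group by group in section~\ref{sec:tables}, which is independent of the rest of the paper.

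\section{Expansions and the vanishing of coefficients}\label{sec:exp}

We identify the Lie algebra $\fg$ with its dual by the Killing form, and identify nilpotent orbits over different algebraically closed fields of characteristic zero by their weighted Dynkin diagrams. If $v$ is finite, $WF(\pi_v)$ is the Zariski closure of the orbits that occur in the local character expansion of $\pi_v$. If $v$ is real, it is the associated variety of the annihilator of $\pi_v$. If $v$ is complex, that variety is a product $\overline{\cO}\times\overline{\cO}$, and we set $WF(\pi_v)=\overline\cO$.

Let $S\in\fg(k)$ be such that $\operatorname{ad}S$ is diagonalizable with rational eigenvalues, and let $f\in\fg(k)$ satisfy $[S,f]=-2f$. Let $N_{S,f}$ be the unipotent group whose Lie algebra is the sum of the eigenspaces with eigenvalue greater than 1 and the centralizer of $f$ in the $1$-eigenspace. With $\chi$ a fixed nontrivial character of $k\backslash\A$, the \emph{Fourier coefficient} attached to $(S,f)$ is
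\begin{equation}\label{coef}
 F_{S,f}(g) \ = \ \int_{N_{S,f}(k)\backslash N_{S,f}(\A)}F(ng)\,\chi(\langle f,\log n\rangle)^{-1}\,dn\,.
\end{equation}
We say that it is supported on the orbit of $f$. The integrals (\ref{whit}) are of this form, with $f$ a principal nilpotent element of the Levi subalgebra determined by the support of $\psi$.

\begin{thm}[Matumoto \cite{Ma}, M\oe glin-Waldspurger \cite{MW}, Varma \cite{Va}]\label{thm:vanish}
If $F_{S,f}\not\equiv0$ for some $F$ in an automorphic representation $\pi$, then $f\in WF(\pi_v)$ for every place $v$.
\end{thm}

Among the coefficients (\ref{coef}) are the \emph{Levi-distinguished} ones. These are formed by taking the constant term along a $k$-parabolic subgroup $MU$, possibly $G$ itself, and then a Fourier coefficient on $M$ attached to an element $f$ which is $k$-distinguished in the Lie algebra $\fm$ of $M$. If $f$ is principal in $\fm$, the result is a left $G(k)$-translate of an integral (\ref{whit}), and the support of $\psi$ is the set of simple roots of a standard conjugate of $M$.

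\begin{thm}[Gourevitch-Gustafsson-Kleinschmidt-Persson-Sahi {\cite[\S1.1]{red}}]\label{thm:red}
Every automorphic form is expressed by sums and integrals of its Levi-distinguished coefficients. In particular, it vanishes if they all do.
\end{thm}

\section{Distinguished elements and small representations}\label{sec:small}

The orbits in $\fg$ whose closures do not contain $A_2$ are zero and those of type $rA_1$, $r\le 4$. Their elements satisfy $(\operatorname{ad}f)^4=0$, because the highest root takes a value at most 3 on their weighted diagrams \cite[Ch.~13]{Ca}. Note also that a nilpotent element is $k$-distinguished exactly when the centralizer of a $k$-rational $\mathfrak{sl}_2$-triple containing it is anisotropic modulo the center.

\begin{lem}\label{lem:height}
Let $\mathfrak s$ be a split, simple, simply laced Lie algebra over $k$ which contains a $k$-distinguished element $f$ with $(\operatorname{ad}f)^4=0$. Then $\mathfrak s=\mathfrak{sl}_2$.
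\end{lem}
\begin{proof}
In type $A_n$, Jordan canonical form shows that $f$ is principal. Then $(\operatorname{ad}f)^{2n}\ne0$, so $n=1$.

In type $D_n$ with $n\ge4$, the hypothesis allows only Jordan blocks of size at most 3 in the vector representation, and at most one of size 3. Blocks of size 2 would contribute a split symplectic group to the centralizer, so there are none. The triple therefore acts trivially on a nondegenerate subspace of codimension at most 3. This subspace meets an $n$-dimensional isotropic subspace nontrivially, so its orthogonal group is isotropic, a contradiction.

In type $E_n$, theorem~\ref{thm:orbits} shows that the closure of the orbit of $f$ contains one of the five orbits tabulated in the introduction. On each of them $(\operatorname{ad}f)^4\neq0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:whit}(a)]
Suppose that a Levi-distinguished coefficient, attached to $M$ and $f$, is nonzero on $\pi$. By theorem~\ref{thm:vanish} we have $f\in WF(\pi_v)$, and hence $(\operatorname{ad}f)^4=0$. The component of $f$ in each simple factor of $\fm$ is $k$-distinguished there. By lemma~\ref{lem:height} every such factor is $\mathfrak{sl}_2$, and $f$ is principal in $\fm$. The coefficient is thus a translate of an integral (\ref{whit}) whose character is supported on pairwise orthogonal roots. Now apply theorem~\ref{thm:red}.
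\end{proof}

A support of size $r$ is needed only if an orbit of type $rA_1$ lies in $WF(\pi_v)$. For minimal $\pi_v$ this recovers the statement in \cite{MS}.

\begin{proof}[Proof of theorem~\ref{thm:cusp}(a)]
By theorem~\ref{thm:red}, some Levi-distinguished coefficient is nonzero on $\pi$. Cuspidality forces $M=G$, so its element $f$ is $k$-distinguished in $\fg$. The closure of the orbit of $f$ contains $\cO(G,k)$ by theorem~\ref{thm:orbits}, and lies in every $WF(\pi_v)$ by theorem~\ref{thm:vanish}.
\end{proof}

\section{A residual representation with no Whittaker coefficients}\label{sec:res}

In this section and the next we may assume that $G$ is adjoint. Indeed, a local representation of the adjoint group pulls back under an isogeny to a finite direct sum of irreducible representations, which are conjugate under the adjoint group and so have the same complexified wavefront set as the original. The forms in an automorphic representation therefore pull back to a nonzero semisimple space of forms, and we may take any irreducible summand. Cuspidality, square-integrability, and the vanishing of (\ref{whit}) are all preserved.

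Let $P=MU$ be the standard parabolic subgroup whose Levi component has the simple roots $\a_2,\a_3,\a_4,\a_5$. This is the only standard Levi subgroup of type $D_4$. Its center $Z$ is a split torus, and $M(\A)/Z(\A)=PGSO_8(\A)$. We identify roots with coroots by the invariant form for which $\langle\a,\a\rangle=2$, and write $q$ for the size of the residue field at a finite place $v$.

\subsection{A cusp form on $D_4$}

Fix a cuspidal representation $\tau$ of $PGL_2(\A)$ which is supercuspidal at two finite places $v_1,v_2$. Write its Satake eigenvalues as $q^{\pm\nu_v}$, so that $|\operatorname{Re}\nu_v|<\frac12$.

\begin{lem}\label{lem:sigma}
There is a cuspidal representation $\sigma$ of $PGSO_8(\A)$ whose Satake parameter at almost every $v$ has the eigenvalues
\begin{equation}\label{eig}
 q,\ \ 1,\ \ 1,\ \ q^{-1},\ \ q^{\pm\nu_v\pm1/2}
\end{equation}
in each of the three 8-dimensional fundamental representations of $Spin_8(\C)$.
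\end{lem}
\begin{proof}
Let $\Sigma$ be whichever of $\{v_1\}$ and $\{v_1,v_2\}$ satisfies $(-1)^{|\Sigma|}=\varepsilon(\frac12,\tau)$. Since $\Sigma$ is nonempty, the Saito-Kurokawa lift attached to $(\tau,\Sigma)$ is a cuspidal representation $\Pi$ of $PGSp_4(\A)$. Its component at $v_1$ is supercuspidal and nongeneric, and its Satake eigenvalues in the 4-dimensional representation are $q^{\pm\nu_v},q^{\pm1/2}$ \cite{Sc}.

A nongeneric supercuspidal representation of $GSp_4$ has no theta lift to the split group $GSO_6$ \cite[\S5]{GT}, so the global lifts of $\Pi$ to this and all smaller split even orthogonal groups vanish. The lift to the split $GSO_8$ is therefore cuspidal by the tower property \cite{Ra}, and it is nonzero because we are in the stable range. Let $\sigma$ be an irreducible summand. Its Satake parameter is the image, under $Spin_5(\C)\times Spin_3(\C)\to Spin_8(\C)$, of the parameters of $\Pi_v$ and of the trivial representation of $PGL_2$ \cite{CG}. The vector representation restricts to the sum of the 5- and 3-dimensional representations, and each half-spin representation restricts to the tensor product of the 4- and 2-dimensional ones. All three give (\ref{eig}).
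\end{proof}

We regard $\sigma$ as a representation of $M(\A)$. The roots
\[
 \beta_1=\a_2+\a_3+\a_4\,,\qquad \beta_2=\a_2+\a_4+\a_5\,,\qquad\beta_3=\a_3+\a_4+\a_5
\]
are orthogonal to each other and to $\a_4$. Put $\mu=\frac12(\beta_1+\beta_2+\beta_3)$. The element $q^{\mu+\nu_v\a_4}$ of $Spin_8(\C)$ also has the eigenvalues (\ref{eig}) in all three representations, and these determine a semisimple conjugacy class. Thus $\sigma_v$ is the spherical representation with parameter $\mu+\nu_v\a_4$. Let $\lambda_0$ be the vector orthogonal to the roots of $M$ such that
\begin{equation}\label{lambda0}
 \langle\lambda_0,\a_1\rangle=\langle\lambda_0,\a_6\rangle=2\,,\qquad \langle\lambda_0,\a_7\rangle=\langle\lambda_0,\a_8\rangle=1\,.
\end{equation}
Here and below we omit any simple roots that $G$ does not have.

\begin{lem}\label{lem:A2}
The spherical representation of $G(k_v)$ with parameter $\lambda_0+\mu+\nu_v\a_4$ has wavefront set contained in the closure of the orbit $A_2$.
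\end{lem}
\begin{proof}
The roots orthogonal to $\a_4$ are those of the Levi component $L$ of a Heisenberg parabolic subgroup $Q$, and $L$ has type $A_5$, $D_6$, or $E_7$. A simple system for $L$ consists of the chain $\beta_1,\a_1,\beta_3,\a_6,\beta_2$, together with $\a_7$ and $\a_8$. We have $\langle\mu,\beta_i\rangle=1$ and $\langle\mu,\a_1\rangle=\langle\mu,\a_6\rangle=-1$. Hence $\lambda_0+\mu$ pairs to 1 with each of these simple roots and to 0 with $\a_4$, so it equals $\rho_L$. The representation is consequently a constituent of one induced from a character of $Q(k_v)$. Its wavefront set lies in the closure of the Richardson orbit of $Q$ \cite{MW}, which is $A_2$.
\end{proof}

\subsection{Intertwining operators}

Let $E(\phi,\lambda)$ be the Eisenstein series induced from $\sigma$, where $\lambda$ is orthogonal to the roots of $M$. We use the general theory in \cite{MWbook}. The constant term along $P$ is a sum of intertwining operators $\cM(w,\lambda)\phi$, over the Weyl group elements $w$ which permute $\a_2,\ldots,\a_5$. Let $w_0$ be the one which makes every root in $U$ negative.

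The operator $\cM(w,\lambda)$ is a product of rank one operators, one for each positive root $b$ of $Z$ that $w$ makes negative. This factor depends on $s=\langle\lambda,\beta\rangle$, where $\beta$ is any root of $G$ which restricts to $b$. It belongs to a Levi subgroup $M'\supset M$ of type $D_4+A_1$ or $D_5$; the relevant unipotent radical is abelian in both cases, so $2b$ is never a root. The inducing representation is a twist of $\sigma$ by a diagram automorphism, and therefore still satisfies lemma~\ref{lem:sigma}. We keep the name $\sigma$ for it. On vectors which are spherical outside a large finite set of places $T$, the Gindikin-Karpelevich formula contributes the factor $L_b(s)/L_b(s+1)$, where
\begin{equation}\label{Lb}
 L_b(s)\ =\ \begin{cases}\zeta^T(s) & \text{in type } D_4+A_1,\\[2pt]
 \zeta^T(s-1)\,\zeta^T(s)^2\,\zeta^T(s+1)\,L^T(s-\frac12,\tau)\,L^T(s+\frac12,\tau)&\text{in type }D_5.\end{cases}
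\end{equation}
Any pole of a rank one operator at a point $s>0$ is simple, and the residues there of the Eisenstein series on $M'$ are square-integrable modulo the center \cite[IV.3.11]{MWbook}. The next lemma controls these poles without any knowledge of the ramified components of $\sigma$.

\begin{lem}\label{lem:holo}
The rank one operators are holomorphic at real $s>1$ in type $D_4+A_1$, and at real $s>2$ in type $D_5$.
\end{lem}
\begin{proof}
The first range is that of absolute convergence. In type $D_5$, fix $v\notin T$ and let $I(s)$ be the representation of $M'(k_v)$, trivial on the center, which is induced from $\sigma_v$ with parameter $s>2$. By (\ref{eig}), the parameter of its spherical constituent pairs with each of the eight roots of the unipotent radical to a number of real part at least $s-1>1$.

This has two consequences. First, $I(s)$ is a quotient of an unramified principal series with dominant parameter. As $M'$ has connected center, $I(s)$ is generated by its spherical vector; dually, every nonzero submodule of $I(-s)$ contains the spherical vector. Second, the local intertwining operator $I(s)\to I(-s)$ is the restriction of a product of eight $SL_2$ operators on principal series, each of which is holomorphic and invertible. It is therefore injective. Together these show that $I(s)$ is irreducible for all $s>2$, and that the operator defines a continuous family of nondegenerate invariant Hermitian forms on these representations.

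If the global operator had a pole at $s_1>2$, the residues would form a nonzero unitary quotient of the globally induced representation, and so $I(s_1)$ would be unitary. The forms would then be definite for all $s>2$. This is impossible, since the spherical function of $I(s)$ is unbounded for large $s$.
\end{proof}

\subsection{The residue}

\begin{proof}[Proof of theorem~\ref{thm:whit}(b)]
For a root $\beta=\sum n_i\a_i$ in $U$ we have
\[
 \langle\lambda_0,\beta\rangle\ =\ 2n_1+2n_6+n_7+n_8\,.
\]
The simple roots of $Z$ are the restrictions of $\a_1$ and $\a_6$, which are of type $D_5$ with $s=2$, and those of $\a_7$ and $\a_8$, which are of type $D_4+A_1$ with $s=1$. Every other positive root of $Z$ has $s\ge2$. If it is of type $D_5$, then $\beta$ is not orthogonal to the roots of $M$, so $n_1+n_6\geq1$ and $s\ge3$. Put
\[
 \ell(\lambda)\ =\ \prod_{i\notin\{2,3,4,5\}}\langle\lambda-\lambda_0,\a_i\rangle\,.
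\]
By lemma~\ref{lem:holo}, each $\ell(\lambda)\cM(w,\lambda)$ is holomorphic at $\lambda_0$. It vanishes there unless $w$ makes all the simple roots of $Z$ negative, that is, unless $w=w_0$.

For $w=w_0$ it does not vanish. By (\ref{Lb}), the factor $L_b(s)/L_b(s+1)$ has a simple pole at $\lambda_0$ when $b$ is simple, and is otherwise an absolutely convergent Euler product there. So $\ell(\lambda)$ times the product of these factors is finite and nonzero at $\lambda_0$. Along a generic line through $\lambda_0$, each local operator at a place in $T$ has either a pole or a nonzero value at $\lambda_0$, as one sees by applying it to sections supported in the open Bruhat cell and evaluating at the identity.

The singularities of a cuspidal Eisenstein series are those of its constant terms. Hence $\ell(\lambda)E(\phi,\lambda)$ is holomorphic at $\lambda_0$, and its values there form a nonzero quotient of the induced representation. Their only cuspidal exponent is $w_0\lambda_0$, which lies in the open negative chamber. By Langlands' criterion \cite[I.4.11]{MWbook} they are square-integrable, so we may choose an irreducible summand $\pi$. For almost all $v$, the component $\pi_v$ is the spherical representation of lemma~\ref{lem:A2}.

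The integral $W_\psi$ factors through the constant term along the standard parabolic subgroup whose Levi component is determined by the support of $\psi$. Since the cuspidal support of $\pi$ lies on $M$, this constant term is zero unless the support contains $\a_2,\ldots,\a_5$. In that case $W_\psi$ is supported on an orbit whose closure contains $D_4$, and it vanishes by lemma~\ref{lem:A2} and theorem~\ref{thm:vanish}. Thus every $W_\psi$ vanishes on $\pi$. Part (a) now shows that each $WF(\pi_v)$ contains $A_2$, and so it equals the closure of $A_2$ for almost all $v$.
\end{proof}

\section{Cusp forms with a small component}\label{sec:cusp}

We begin by recalling the standard construction of cusp forms by Poincar\'e series.

\begin{lem}\label{lem:poincare}
Let $\delta$ be an irreducible supercuspidal representation of $G(k_v)$ for a finite place $v$, or an integrable discrete series representation for a real place $v$. Then $\delta$ is a component of a cuspidal automorphic representation.
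\end{lem}
\begin{proof}
Let $\varphi=\varphi_v\otimes\varphi^v$ with $\varphi(1)=1$, where $\varphi_v$ is a $K$-finite matrix coefficient of $\delta$, and $\varphi^v$ is a convolution of two factorizable, smooth, compactly supported functions. Then $\varphi$ is the convolution of a smooth compactly supported function with an integrable one, so $\sum_{\gamma\in G(k)}\varphi(\gamma g)$ converges absolutely to a bounded function. At some other finite place, take the factor of $\varphi$ to be the characteristic function of a shrinking compact open subgroup. By dominated convergence the value of the sum at $g=1$ tends to 1, so we may assume the sum is nonzero. Its constant terms vanish, because every translate of $\varphi_v$ has integral zero over the unipotent radical of any proper parabolic subgroup. It is thus a nonzero vector in the $\delta$-isotypic part of the cuspidal spectrum.
\end{proof}

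\begin{proof}[Proof of theorem~\ref{thm:cusp}(b)]
By lemma~\ref{lem:poincare} it is enough to find a suitable $\delta$.

Suppose first that $v$ is real and that $G$ has type $E_7$ or $E_8$. Grade $\fg(\C)$ by the coefficient of $\a_2$ or $\a_1$, respectively. The pieces of positive degree are $\fu_1$ and $\fu_2$, with $\dim\fu_1=35$ or 64. The weighted diagram of $\cO(G,k)$ shows that this orbit meets $\fu_1$ in a dense subset. The involution which acts by $(-1)^i$ in degree $i$ has $(-1)$-eigenspace $\fu_1\oplus\fu_{-1}$, of dimension 70 or 128, so it is a Cartan involution for the split real form. It fixes our Cartan subalgebra, and the noncompact positive roots are those in $\fu_1$.

Let $\delta$ be a discrete series representation whose Harish-Chandra parameter is dominant for this positive system, and far enough from the walls for $\delta$ to be integrable \cite{HS}. On the identity component of $G(k_v)$, the associated variety of a discrete series representation is the $K_\C$-saturation of the span of its noncompact positive root spaces, up to a choice of sign \cite{Ya}. The variety of the annihilator is the closure of the $G(\C)$-saturation of the associated variety \cite{Vo}. Thus $WF(\delta)=\overline{G(\C)\cdot\fu_1}=\overline{\cO(G,k)}$.

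In the remaining cases let $v$ be a finite place of large residual characteristic. Let $x$ be a vertex of the building, and $\rho$ an irreducible cuspidal representation of the finite reductive quotient of its parahoric subgroup. There is a supercuspidal representation $\delta$ of depth zero which contains $\rho$. By \cite[\S5]{AGS} and \cite[\S2]{CMO}, which build on \cite{BM}, its wavefront set is found as follows. Take the Kawanaka wavefront orbit of $\rho$, and the corresponding orbit of the subalgebra of $\fg(\C)$ with the same root system as the reductive quotient. Then $WF(\delta)$ is the closure of the orbit in $\fg(\C)$ which contains it.

The cuspidal unipotent representations $E_6[\theta]$ of $E_6(\F_q)$ and $E_7[\xi]$ of $E_7(\F_q)$ lie in the families attached to the self-dual special orbits $D_4(a_1)$ and $A_4+A_1$ \cite[Ch.~13]{Ca}, which are therefore their Kawanaka wavefront orbits \cite[Theorem~11.2]{Lu}. Taking $x$ hyperspecial settles $E_6$ and the last row of the table. For $E_8$ take $x$ of type $E_6+A_2$. Form the tensor product of $E_6[\theta]$ with a cuspidal representation of $PGL_3(\F_q)$, and let $\rho$ be a constituent of its pullback to the reductive quotient. Its wavefront orbit is the product of $D_4(a_1)$ with the principal orbit of $A_2$. This meets a Levi subalgebra of $E_8$ of type $D_4+A_2$ in a distinguished orbit, and so lies in the orbit with Bala-Carter label $D_4(a_1)+A_2$.
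\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:PS}]
Only the last sentence needs comment. The proof of theorem~\ref{thm:cusp}(a) gives, for every cuspidal $\pi$, a nonzero Fourier coefficient on an orbit whose closure contains $\cO(G,k)$. For the representations just constructed, theorem~\ref{thm:vanish} shows that all coefficients supported outside $WF(\delta)$ vanish.
\end{proof}

\section{Rational structure of small nilpotent orbits}\label{sec:tables}

We now prove theorem~\ref{thm:orbits}. The statement concerns only $\fg$, so we take $G$ simply connected. Complete a nonzero nilpotent $f\in\fg(k)$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$ over $k$, and let $C$ be the identity component of its centralizer. We must show that $C$ is isotropic whenever the closure of the orbit of $f$ omits $\cO(G,k)$. The weighted diagrams, the closure order, and the types of $C$ over $\bar k$ are taken from \cite[Ch.~13]{Ca}.

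The centralizer $L$ of $h$ is a split Levi subgroup containing $C$. Its simple roots are the nodes labeled zero in the weighted diagram; let $r$ be its number of positive roots. We write $[m]$ for the $m$-dimensional irreducible representation of $\mathfrak{sl}_2$.

\begin{lem}\label{lem:tests}
The group $C$ is isotropic over $k$ in each of the following situations.
\begin{enumerate}
\item[(1)] $\dim C>r$.
\item[(2)] $C_{\bar k}$ has a simple factor $H$ of type $A_1$, and in some representation $V$ of $G$, a representation $[m]\otimes[n]$ of the triple and of $H$, with $n$ even, has odd multiplicity.
\item[(3)] $k$ is totally imaginary, and $C_{\bar k}$ has a simple factor which is not of type $A$.
\item[(4)] $k$ is totally imaginary, $[C,C]$ has type $A_{n-1}$ with $n\ge3$, and its standard representation has multiplicity one in some representation defined over $k$.
\end{enumerate}
\end{lem}
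\begin{proof}
(1) Let $B$ be a Borel $k$-subgroup of $L$. Then $\dim (C\cap B)\ge\dim C-r>0$. A $k$-subgroup of positive dimension in the split solvable group $B$ contains $\mathbb G_a$ or $\mathbb G_m$, and an anisotropic reductive group contains neither.

(2) Let $k'$ be the field of definition of $H$. The simply connected cover of $H$ is $SL_1(D)$ for a quaternion algebra $D$ over $k'$, and $C$ contains a group isogenous to its restriction of scalars. Since $G$ is split, $V$ is defined over $k$, so the multiplicity space of $[m]$ in $V$ gives a representation of $SL_1(D)$ defined over $k'$. If $D$ were a division algebra, each $[n]$ with $n$ even would have even multiplicity in it \cite{Ti}. Hence $D$ is split.

(3) The field of definition of the factor is again totally imaginary, and over such a field every anisotropic absolutely simple group has type $A$ \cite[Theorem~6.25]{PR}.

(4) Let $K/k$ be the extension of degree at most 2 over which $[C,C]$ becomes an inner form. Up to isogeny it is then $SL_1(D)$, for a central simple $K$-algebra $D$ of degree $n$. The index of $D$ divides the multiplicity of the standard representation in any representation defined over $K$ \cite{Ti}, so $D$ is split. Thus $[C,C]$ is isogenous to $SL_n$, or to the special unitary group of a Hermitian form in $n$ variables. The underlying quadratic form has $2n\ge6$ variables, so it is isotropic over a totally imaginary field.
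\end{proof}

\subsection{Type $E_6$}

There are ten nonzero orbits whose closures omit $D_4(a_1)$. Part (1) of the lemma applies to eight of them:
\begin{center}\begin{tabular}{|c|c|c|c|c|}
\hline
Orbit & Diagram & Type of $C$ & $\dim C$ & $r$\\ \hline
$A_1$ & 010000 & $A_5$ & 35 & 15\\
$2A_1$ & 100001 & $B_3+T_1$ & 22 & 12\\
$3A_1$ & 000100 & $A_2+A_1$ & 11 & 7\\
$A_2$ & 020000 & $2A_2$ & 16 & 15\\
$A_2+A_1$ & 110001 & $A_2+T_1$ & 9 & 6\\
$2A_2$ & 200002 & $G_2$ & 14 & 12\\
$A_3$ & 120001 & $B_2+T_1$ & 11 & 6\\
$A_3+A_1$ & 011010 & $A_1+T_1$ & 4 & 3\\ \hline
\end{tabular}\end{center}

The orbit $A_2+2A_1$ has diagram 001010. Every root of degree 2 has coefficient 1 at both $\a_3$ and $\a_5$. The split torus in the direction $\varpi_3^\vee-\varpi_5^\vee$ therefore centralizes the triple.

The last orbit is $2A_2+A_1$, for which $C$ has type $A_1$. Under a triple of type $2A_2$ and its centralizer $G_2$ we have
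\[
 \mathbf{27}\ =\ [3]\otimes\mathbf 7\ \oplus\ ([5]\oplus[1])\otimes\mathbf 1\,.
\]
Adding a long root triple of $G_2$ gives a triple of type $2A_2+A_1$, and $C$ is the short root $SL_2$ which commutes with it. Since $\mathbf 7=[2]\otimes[2]\oplus[1]\otimes[3]$, the representation $[4]\otimes[2]$ occurs exactly once in $\mathbf{27}$, and part (2) applies.

\subsection{Type $E_7$}

Part (1) applies to the following orbits:
\begin{center}\begin{tabular}{|c|c|c|c|c|}
\hline
Orbit & Diagram & Type of $C$ & $\dim C$ & $r$\\ \hline
$A_1$ & 1000000 & $D_6$ & 66 & 30\\
$2A_1$ & 0000010 & $B_4+A_1$ & 39 & 21\\
$(3A_1)''$ & 0000002 & $F_4$ & 52 & 36\\
$(3A_1)'$ & 0010000 & $C_3+A_1$ & 24 & 16\\
$A_2$ & 2000000 & $A_5$ & 35 & 30\\
$4A_1$ & 0100001 & $C_3$ & 21 & 15\\
$A_2+A_1$ & 1000010 & $A_3+T_1$ & 16 & 13\\
$A_3$ & 2000010 & $B_3+A_1$ & 24 & 13\\
$(A_3+A_1)''$ & 2000002 & $B_3$ & 21 & 20\\
$(A_3+A_1)'$ & 1001000 & $3A_1$ & 9 & 8\\
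$D_4$ & 2020000 & $C_3$ & 21 & 15\\
$(A_5)''$ & 2000022 & $G_2$ & 14 & 12\\ \hline
\end{tabular}\end{center}

Five further orbits meet the Levi subalgebra of type $D_6$, with the following Jordan types on its vector representation:
\begin{center}\begin{tabular}{|c|c|c|c|c|c|}
\hline
Orbit & $A_2+2A_1$ & $D_4(a_1)$ & $A_3+2A_1$ & $D_4(a_1)+A_1$ & $A_3+A_2$\\ \hline
Partition & $3^3\,1^3$ & $5\,3\,1^4$ & $4^2\,3\,1$ & $5\,3\,2^2$ & $5\,3^2\,1$\\
Type of $C$ & $3A_1$ & $3A_1$ & $2A_1$ & $2A_1$ & $A_1+T_1$\\ \hline
\end{tabular}\end{center}
Over $\bar k$, the root $SL_2$ which centralizes $D_6$ lies in $C$. It is one of the simple factors of $C$, because its Dynkin index is 1, whereas a subgroup embedded diagonally in several factors has index at least 2. Under $D_6+A_1$ we have $\mathbf{56}=(\mathbf{12},\mathbf 2)\oplus(\mathbf{32},\mathbf 1)$. Each partition has a part of odd multiplicity, so part (2) applies.

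For $2A_2$ and $2A_2+A_1$ we use the subgroup $G_2\times Sp_6$, under which $\mathbf{56}=(\mathbf 7,\mathbf 6)\oplus(\mathbf 1,\mathbf{14})$ with $\mathbf{14}\subset\bigwedge^3\mathbf 6$. Under $SO_3\times SL_2\subset Sp_6$,
\[
 \mathbf 6\ =\ [3]\otimes[2]\,,\qquad \mathbf{14}\ =\ [5]\otimes[2]\ \oplus\ [1]\otimes[4]\,.
\]
The group $SO_3$ gives a triple of type $2A_2$, with $C$ of type $G_2+A_1$. Adding a long root triple of $G_2$ gives one of type $2A_2+A_1$, with $C$ of type $2A_1$. In both cases the $SL_2$ inside $Sp_6$ is a simple factor of $C$, and $[1]\otimes[4]$ occurs exactly once in $\mathbf{56}$. Part (2) applies again.

The orbits treated so far include all the nonzero ones whose closures omit $A_2+3A_1$. Now let $k$ be totally imaginary. Part (3) applies to $A_2+3A_1$ and $D_4+A_1$, for which $C$ has type $G_2$ and $B_2$. For the orbit $A_4$ it has type $A_2+T_1$. Under $A_4+A_2$, the representation $\mathbf{56}$ is the sum of pieces of dimensions $(\mathbf 5,\mathbf 3)$, $(\mathbf{10},\mathbf 1)$, $(\mathbf 1,\mathbf 3)$ and their duals. The triple acts on $\mathbf 5$ as $[5]$ and on $\mathbf{10}$ as $[7]\oplus[3]$. So the multiplicity space of $[5]$ is $\mathbf 3\oplus\bar{\mathbf 3}$, and part (4) applies. Every remaining nonzero orbit contains $A_3+A_2+A_1$ in its closure.

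\subsection{Type $E_8$}

Part (1) applies to the following orbits:
\begin{center}\begin{tabular}{|c|c|c|c|c|}
\hline
Orbit & Diagram & Type of $C$ & $\dim C$ & $r$\\ \hline
$A_1$ & 00000001 & $E_7$ & 133 & 63\\
$2A_1$ & 10000000 & $B_6$ & 78 & 42\\
$3A_1$ & 00000010 & $F_4+A_1$ & 55 & 37\\
$A_2$ & 00000002 & $E_6$ & 78 & 63\\
$4A_1$ & 01000000 & $C_4$ & 36 & 28\\
$A_2+A_1$ & 10000001 & $A_5$ & 35 & 30\\
$A_2+2A_1$ & 00000100 & $B_3+A_1$ & 24 & 23\\
$A_3$ & 10000002 & $B_5$ & 55 & 30\\ \hline
\end{tabular}\end{center}

The orbits $A_2+3A_1$, $D_4(a_1)+A_1$, and $A_3+A_2+A_1$ meet $E_7$, and $C$ has type $G_2+A_1$, $3A_1$, and $2A_1$, respectively. The root $SL_2$ which centralizes $E_7$ is a simple factor of $C$. In the first case this is because the factor $G_2$ lies in $E_7$, and in the other two it follows from the Dynkin index as before. Under $E_7+A_1$,
\[
 \mathbf{248}\ =\ (\mathbf{133},\mathbf 1)\oplus(\mathbf{56},\mathbf 2)\oplus(\mathbf 1,\mathbf 3)\,.
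\]
The multiplicity of the largest Jordan block of $f$ on $\mathbf{56}$ is the dimension of the top eigenspace of $h$. That eigenspace is the irreducible representation of highest weight $\varpi_7$ of the centralizer of $h$ in $E_7$. The three weighted diagrams in $E_7$ are 0200000, 0110001, and 0000200, so the multiplicities are 7, 1, and 3. They are odd, and part (2) applies.

The orbits treated so far include all the nonzero ones whose closures omit $2A_2$. Now let $k$ be totally imaginary. Part (3) applies to the following orbits:
\begin{center}\begin{tabular}{|c|c||c|c||c|c|}
\hline
Orbit & Type of $C$ & Orbit & Type of $C$ & Orbit & Type of $C$\\ \hline
$2A_2$ & $2G_2$ & $D_4(a_1)$ & $D_4$ & $A_3+2A_1$ & $B_2+A_1$\\
$2A_2+A_1$ & $G_2+A_1$ & $D_4$ & $F_4$ & $A_3+A_2$ & $B_2+T_1$\\
$A_3+A_1$ & $B_3+A_1$ & $2A_2+2A_1$ & $B_2$ & $D_4+A_1$ & $C_3$\\ \hline
\end{tabular}\end{center}
For the orbit $A_4$, the group $C$ is the second factor of the subgroup of type $A_4+A_4$, under which
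\[
 \mathbf{248}\ =\ (\mathbf{24},\mathbf 1)\oplus(\mathbf 1,\mathbf{24})\oplus(\mathbf 5,\mathbf{10})\oplus(\bar{\mathbf 5},\overline{\mathbf{10}})\oplus(\mathbf{10},\bar{\mathbf 5})\oplus(\overline{\mathbf{10}},\mathbf 5)\,.
\]
The multiplicity space of $[7]$ is $\mathbf 1\oplus\mathbf 5\oplus\bar{\mathbf 5}$, so part (4) applies. Every remaining nonzero orbit contains $D_4(a_1)+A_2$ in its closure. This completes the proof of theorem~\ref{thm:orbits}. \qed

\end{document}
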